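\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dv}{div}
\allowdisplaybreaks
\numberwithin{equation}{section}

\title{Bubble resolution for Landau-Lifshitz flows from $\R^2$\\ to K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}
We describe all finite energy solutions of the dissipative Landau-Lifshitz flow from $\R^2$ into a compact K\"ahler manifold near their final time, finite or infinite. First, every sequence of times has a subsequence along which the solution splits, in the energy space, into a body map and finitely many harmonic spheres. Neither the energy nor the target is restricted. Second, if the target is a surface or a homogeneous space, the splitting also holds uniformly and the body map is continuous. For surfaces it is H\"older continuous. Third, continuity fails for a smooth K\"ahler metric on $(\mathbb{CP}^1)^4$. For the harmonic map heat flow, the first two results do not need a complex structure.

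\bigskip

\section{Introduction}
Let $(\N,J,h)$ be a compact connected K\"ahler manifold. This paper concerns the Landau-Lifshitz (LL) flow on the plane,
\begin{equation}\label{LL}
\begin{cases}
\partial_tu=\alpha\tau(u)-\beta J\tau(u),\\
u(0)=u_0,
\end{cases}
\end{equation}
where $u:[0,T)\times\R^2\to\N$, $\tau(u)=\sum_i\nabla_i\partial_iu$ is the tension field, $\alpha>0$ and $\beta\in\R$. The flow dissipates the energy
$$E(u)=\int_{\R^2}e(u)\,dx,\qquad e(u)=\tfrac12|\nabla u|^2 .$$
For the round sphere $\mathbb S^2$, (\ref{LL}) is the Landau-Lifshitz-Gilbert equation of ferromagnetism. For $\beta=0$ it is the harmonic map heat flow. In that case $J$ plays no role, and we allow $\N$ to be any closed connected Riemannian manifold.

The existence theory goes back to Struwe \cite{S1} for the heat flow, and to Guo and Hong \cite{GH} and Harpes \cite{Ha} for the Landau-Lifshitz-Gilbert equation. Li and Zhao \cite{LZ} treated (\ref{LL}) with $u_0\in W^{1,2}(\R^2;\N)$. Their solution is continuous in $W^{1,2}$ and smooth for $0<t<T$, where either $T=\infty$ or energy concentrates at a point as $t\to T$. It continues as a weak solution with finitely many singular points. Singularities do occur \cite{CDY,XZ}.

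The main theorem of \cite{LZ} states that, if $\N$ is a Riemann surface and $E(u_0)$ is below the least energy of a harmonic sphere, then $T=\infty$ and $E(u(t))\to0$. For $\N=\mathbb S^2$, Chung and Han \cite{CH} proved global existence for data of degree zero with energy below $8\pi$. At higher energies one expects the solution to split into a body map and harmonic spheres. For the heat flow this is classical along well chosen times \cite{Q,DT,QT,LW}. Along arbitrary times one can still extract bubbles, but the tension is not controlled, and the problem is whether anything remains in the necks between them. Jendrej, Lawrie and Schlag \cite{JLS} proved that no energy remains, for the heat flow from $\R^2$ to $\mathbb S^2$. Their proof uses the quantization of energy, and they did not treat general targets or uniform convergence on the necks.

Uniform convergence is tied to continuity of the body map at a finite singular time. Topping \cite{T1} showed that continuity can fail for a smooth target, and conjectured that it holds for real analytic targets. Song and Waldron \cite{SW} obtained H\"older continuity and the absence of necks for almost holomorphic heat flows into targets of nonnegative bisectional curvature. See He, Li and Song \cite{HLS} for refinements, and for an account of the extension to the Landau-Lifshitz-Gilbert equation by Li and Song. Waldron \cite{W} proved continuity and the absence of necks for all heat flows from $\R^2$ to $\mathbb S^2$, by a weighted \L ojasiewicz inequality. Rupflin, Waldron and Woodward \cite{RWW} proved the conjecture at points where a single bubble forms.

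Our proofs have three ingredients. The first replaces quantization. If a neck carried energy, then cutting it at different radii would produce a whole interval of numbers, each a sum of energies of harmonic spheres. Sard's theorem forbids this. The second concerns a Gaussian average of $u$. On a homogeneous space, the conservation laws given by Killing fields (see H\'elein \cite{He}) make the speed of this average quadratic in the quantities dissipated by a monotonicity formula of Struwe's type \cite{S2}. The average therefore travels a finite distance, and no \L ojasiewicz inequality is needed. On a surface, divergence free fields serve the same purpose, with an error controlled by the Hopf differential. The third is an integrality argument in the manner of Allard \cite{A}, which gives a weighted \L ojasiewicz inequality with exponent two for surfaces. The use of the Hopf differential for quantization is due to Topping \cite{T2}. Gaussian weighted Poincar\'e and \L ojasiewicz inequalities were brought to this problem by Waldron \cite{W}.

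We call a smooth solution of (\ref{LL}) with $\sup_tE(u(t))<\infty$ a \emph{regular solution}. After a shift in time, this covers the solution of \cite{LZ} before each singular time and after the last one. A \emph{bubble} is a nonconstant harmonic map $\omega:\R^2\to\N$ of finite energy. It extends to a smooth harmonic map on $\mathbb S^2$ \cite{SU}, so $\omega(\infty)$ is defined. For general targets and general data we prove the following.

\begin{theorem}\label{thm1}
Let $u$ be a regular solution on $[0,T)$, $0<T\le\infty$. If $T<\infty$, there are a finite set $S$ and a finite energy map $u^*$, the body map, such that $u(t)\to u^*$ in $C^\infty_{loc}(\R^2\setminus S)$; put $\rho(t)=\sqrt{T-t}$. If $T=\infty$, let $u^*$ be a constant map and put $S=\{0\}$, $\rho(t)=\sqrt t$.

Every sequence $t_n\to T$ has a subsequence for which there are bubbles $\omega_1,\dots,\omega_K$, $K\ge0$, points $a_{j,n}$ and scales $\lambda_{j,n}>0$ with $\lambda_{j,n}+\dist(a_{j,n},S)=o(\rho(t_n))$, such that
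\begin{gather}
\frac{\lambda_{j,n}}{\lambda_{k,n}}+\frac{\lambda_{k,n}}{\lambda_{j,n}}+\frac{|a_{j,n}-a_{k,n}|^2}{\lambda_{j,n}\lambda_{k,n}}\to\infty\qquad(j\ne k),\label{orth}\\
u(t_n,a_{j,n}+\lambda_{j,n}\,\cdot\,)\to\omega_j\quad\text{smoothly away from finitely many points},\label{conv}
\end{gather}
and the remainder
$$\mathcal R_n=u(t_n)-u^*-\sum_{j=1}^K\Big(\omega_j\Big(\frac{\cdot-a_{j,n}}{\lambda_{j,n}}\Big)-\omega_j(\infty)\Big)$$
satisfies $\|\nabla\mathcal R_n\|_{L^2(\R^2)}\to0$. Moreover $\lim_{t\to T}E(u(t))=E(u^*)+\sum_jE(\omega_j)$.
\end{theorem}

We call $\N$ homogeneous if its isometry group is transitive. Examples are $\mathbb{CP}^l$, Grassmannians, flag manifolds and, for $\beta=0$, round spheres of any dimension.

\begin{theorem}\label{thm2}
Let $\N$ be homogeneous, or a surface with an arbitrary smooth metric. Let $u$ be as in Theorem \ref{thm1}. If $T=\infty$, assume that $u(0)-Q\in L^2$ for some $Q\in\N$ and take $u^*=Q$.

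$(a)$ The map $u^*$ is continuous on $\R^2$, and Theorem \ref{thm1} holds with $\|\mathcal R_n\|_{L^\infty(\R^2)}\to0$ in addition.

$(b)$ If $\N$ is a surface and $T<\infty$, then for some $\gamma>0$ we have $u^*\in C^\gamma(\R^2)$ and
$$\lambda_{j,n}+\dist(a_{j,n},S)=O\big((T-t_n)^{\frac12+\gamma}\big).$$
\end{theorem}

Part $(a)$ proves Topping's conjecture on $\R^2$ for these targets, for arbitrary bubble trees. To our knowledge part $(b)$ is new even for the heat flow into the round $\mathbb S^2$. Part $(a)$ does not extend to all K\"ahler targets.

\begin{theorem}\label{thm3}
There are a smooth K\"ahler metric on $(\mathbb{CP}^1)^4$ and a smooth map $u_0$, constant outside a compact set, for which the solution of (\ref{LL}) with $\alpha=1$, $\beta=0$ blows up in finite time and $u^*$ has no limit at the singular points. In particular $\mathcal R_n$ does not tend to zero in $L^\infty$.
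\end{theorem}

\begin{remark}
Theorem \ref{thm3} adapts Topping's winding example \cite{T1} to the plane and to a K\"ahler target. We do not settle his conjecture for general real analytic targets. We do not claim that the bubbles are independent of the time sequence, which can fail \cite{T1}, or that $\gamma$ is optimal.
\end{remark}

Let $E_*>0$ be the infimum of the energies of bubbles, with $E_*=\infty$ if there are none. For the round $\mathbb S^2$, $E_*=4\pi$. The theorem of Li and Zhao now extends as follows.

\begin{corollary}\label{cor}
Let $u_0\in W^{1,2}(\R^2;\N)$. The solution of (\ref{LL}) is smooth for all $t>0$ and $E(u(t))\to0$ as $t\to\infty$ in each of the following cases:

$(i)$ $\N$ is any compact K\"ahler manifold, $E(u_0)\le E_*$, and $u_0$ is not a bubble;

$(ii)$ $\N$ is a Riemann surface, $u_0$ has degree zero, and $E(u_0)\le2E_*$.
\end{corollary}

Section 2 proves Theorem \ref{thm2}, assuming the results of Section 3. Section 3 proves these results, Theorem \ref{thm1} and Corollary \ref{cor}. Section 4 proves Theorem \ref{thm3}.

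\medskip
\noindent{\bf Function Spaces and Notations}
We embed $\N$ isometrically in $\R^d$, and differences and norms of maps refer to this embedding. As in \cite{LZ}, $v\in W^{1,2}(\R^2;\N)$ means that $v-Q\in W^{1,2}$ for some $Q\in\N$. We write $E(v;\Omega)=\int_\Omega e(v)$, $B_r=B_r(0)$, and $a_n\ll b_n$ for $a_n/b_n\to0$. Repeated indices are summed. Constants depend on $\N,\alpha,\beta$ and a bound $E_0$ for the energy; in statements about a single solution they may depend on it. We set $Z=\alpha-\beta J$ and $z=\alpha-\sqrt{-1}\beta$, so that
$$\partial_tu=Z\tau(u),\qquad|\partial_tu|=|z||\tau(u)|,\qquad\langle\partial_tu,\tau(u)\rangle=\alpha|\tau(u)|^2.$$
Integration by parts then gives, for $\phi(t,x)$ compactly supported in $x$,
\begin{equation}\label{loc}
\frac d{dt}\int\phi\,e(u)=\int\partial_t\phi\,e(u)-\alpha\int\phi|\tau(u)|^2-\int\partial_i\phi\,\langle\partial_tu,\partial_iu\rangle .
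\end{equation}
Finally, $\Sigma$ is the set of all finite sums of energies of bubbles, including $0$.

\section{The proof of Theorem \ref{thm2}}
We begin with two definitions and a summary of what is proved in Section 3. That section uses the definitions, but none of the lemmas of the present section.

\begin{definition}
A sequence $u_n$ of regular solutions on $[-1,0]$ is \emph{almost stationary} if $E(u_n(-1))\le E_0$ and $E(u_n(-1))-E(u_n(0))\to0$.
\end{definition}
Since the energy decreases, $u_n(r_n^2t,x_n+r_nx)$ is then almost stationary for any $x_n\in\R^2$ and $0<r_n\le1$.

\begin{definition}
The target $\N$ \emph{has no necks} if the following holds. Whenever $u_n$ is almost stationary, $0<\lambda_n\ll r_n\le r_n'\ll\ell_n\le1$ and $E(u_n(0);B_{\ell_n}\setminus B_{\lambda_n})\to0$, the oscillation of $u_n(0)$ on $\{r_n\le|x|\le r_n'\}$ tends to zero.
\end{definition}

\begin{proposition}\label{summary}
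$(i)$ Let $u$ be a regular solution, $t_1<t_2$ and $D=E(u(t_1))-E(u(t_2))$. Then
$$D=\alpha\int_{t_1}^{t_2}\|\tau(u)\|_{L^2}^2dt,\qquad\|u(t_2)-u(t_1)\|_{L^2}^2\le C(t_2-t_1)D.$$
The identity (\ref{loc}) holds for bounded Lipschitz weights, and for Lipschitz $\phi:\R^2\to[0,1]$,
\begin{equation}\label{lip}
\Big|\int\phi\,e(u(t_2))-\int\phi\,e(u(t_1))\Big|\le D+C\|\nabla\phi\|_\infty\sqrt{(t_2-t_1)D}.
\end{equation}

$(ii)$ Let $u_n$ be almost stationary. Along a subsequence there are a finite energy harmonic map $\omega$, a finite set $S_0$ and numbers $m_x\in\Sigma\setminus\{0\}$ such that, uniformly in $t\in[-1,0]$,
$$u_n(t)\to\omega\ \text{ in }L^2_{loc},\qquad e(u_n(t))dx\rightharpoonup e(\omega)dx+\sum_{x\in S_0}m_x\delta_x .$$
Moreover $u_n(0)\to\omega$ in $C^\infty_{loc}(\R^2\setminus S_0)$.

$(iii)$ In Theorem \ref{thm1} with $T<\infty$, there is a measure $\mu_T=e(u^*)dx+\sum_{x\in S}m_x\delta_x$, with $m_x>0$, such that as $t\to T$, uniformly over Lipschitz $\phi:\R^2\to[0,1]$,
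\begin{equation}\label{final}
\Big|\int\phi\,e(u(t))-\int\phi\,d\mu_T\Big|\le o(1)\big(1+\rho(t)\|\nabla\phi\|_\infty\big).
\end{equation}
Also $|\nabla^ku^*(x)|\le C_k(1+\dist(x,S)^{-k})$ for $k\ge1$.

$(iv)$ If $\N$ has no necks, then the conclusion of Theorem \ref{thm2}$(a)$ holds.
\end{proposition}

\subsection{Monotonicity and weighted inequalities}
Let $c_0=\alpha/(4|z|^2)$, which is the real part of $1/(4z)$. For $\sigma>0$ put
$$g_\sigma=e^{-c_0|x|^2/\sigma},\qquad\psi_\sigma=\frac1{4\pi z\sigma}e^{-|x|^2/(4z\sigma)},$$
$$F_\sigma(v)=\int g_\sigma\,e(v),\qquad P_\sigma(v)=\int g_\sigma\Big(\sigma|\tau(v)|^2+\frac{|x|^2}\sigma|\nabla v|^2\Big).$$
We omit the subscript when $\sigma=1$. Then $F_\sigma(v)=F(v(\sqrt\sigma\,\cdot))$, and likewise for $P_\sigma$. The kernel satisfies $\partial_\sigma\psi_\sigma=z\Delta\psi_\sigma$, $\int\psi_\sigma=1$, $|\psi|\le Cg$ and $|\nabla\psi|\le C|x|g$.

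\begin{lemma}\label{mono}
For a regular solution and any $t_0$, the function $F_\sigma(u(t_0-\sigma))$ is locally absolutely continuous where defined, and for a.e.\ $\sigma$
$$P_\sigma(u(t_0-\sigma))\le C\sigma\frac d{d\sigma}F_\sigma(u(t_0-\sigma)).$$
\end{lemma}
\begin{proof}
By (\ref{loc}) the derivative equals
$$\int g_\sigma\Big(\frac{c_0|x|^2}{2\sigma^2}|\nabla u|^2+\alpha|\tau(u)|^2-\frac{2c_0}\sigma\langle\partial_tu,x_i\partial_iu\rangle\Big).$$
With $X=|x||\nabla u|/\sigma$ and $Y=|\tau(u)|$, the bracket is at least $\frac{c_0}2X^2+\alpha Y^2-2c_0|z|XY$. This form is positive definite, because $4c_0^2|z|^2=c_0\alpha<2c_0\alpha$.
\end{proof}

Write $\zeta=x_1+\sqrt{-1}x_2$, and let $\Phi=\langle\partial_\zeta v,\partial_\zeta v\rangle$ be the Hopf differential of $v$, the product being complex bilinear. It satisfies $\partial_{\bar\zeta}\Phi=\frac12\langle\tau(v),\partial_\zeta v\rangle$.

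\begin{lemma}\label{poin}
For each smooth $v:\R^2\to\N$ with $E(v)\le E_0$ there is a point $q=q(v)\in\N$ such that
\begin{align}
\int g|v-q|^2&\le C\int g|x|^2|\nabla v|^2,\label{hardy}\\
\int g|v-q||\Phi|&\le CP(v).\label{hopf}
\end{align}
\end{lemma}
\begin{proof}
Since $\dv(xg)=2(1-c_0|x|^2)g$, a bounded smooth $f$ of finite energy satisfies
$$\int(1-c_0|x|^2)|f|^2g=-\int\langle f,x_i\partial_if\rangle g .$$
If $f$ is supported in $\{c_0|x|^2\le\frac12\}$ or in $\{c_0|x|^2\ge\frac32\}$, it follows that $\int g|f|^2\le4\int g|x|^2|\nabla f|^2$. Let $\bar v$ be the mean of $v$ on $A=\{\frac14<c_0|x|^2<2\}$. Take a cutoff $\chi$ that equals $1$ outside $A$ and vanishes on $\{\frac12\le c_0|x|^2\le\frac32\}$. Apply the last inequality to the two pieces of $\chi(v-\bar v)$, and use the Poincar\'e inequality on $A$. This gives (\ref{hardy}) with $\bar v$ in place of $q$. Let $q$ be a point of $\N$ nearest to $\bar v$. Then $|v-q|\le2|v-\bar v|$, which proves (\ref{hardy}).

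For (\ref{hopf}) we may assume $0<\varepsilon:=P(v)^{1/2}<1$. The region $|x|\ge1$ contributes at most $C\varepsilon^2$, since $|\Phi|\le|x|^2|\nabla v|^2$ there. Let now $\chi\in C_c^\infty(B_2)$ equal $1$ on $B_1$. By the equation for $\Phi$ and the Cauchy-Schwarz inequality,
$$\|\partial_{\bar\zeta}(\chi\Phi)\|_{L^1}\le C\varepsilon,\qquad\|\partial_{\bar\zeta}(\chi\zeta\Phi)\|_{L^1}\le C\varepsilon^2 .$$
We use the Cauchy formula $f=(\pi\zeta)^{-1}*\partial_{\bar\zeta}f$. The first bound gives $\int_{B_\varepsilon}|\Phi|\le C\varepsilon^2$. The second gives
$$\int_{B_1\setminus B_\varepsilon}|v-q||\Phi|\le C\varepsilon^2\sup_y\int_{B_1\setminus B_\varepsilon}\frac{|v(x)-q|}{|x||x-y|}\,dx .$$
The part $|x-y|\le\varepsilon$ of the last integral is bounded, because $v$ is bounded. By H\"older's inequality with exponents $2,4,4$, the rest is at most $C\varepsilon^{-1}\|v-q\|_{L^2(B_1)}$. This is bounded by (\ref{hardy}).
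\end{proof}

\subsection{Absence of necks}
Let $\xi$ be a one-form on $\N$ and $P(v)<\infty$. For $\phi=g$ or $\phi=\psi$, integrating $\partial_i(\phi\,\xi(\partial_iv))$ gives
\begin{equation}\label{cons}
\int\Big(\phi\,\xi(\tau(v))+\partial_i\phi\,\xi(\partial_iv)+\phi\,\nabla\xi(\partial_iv,\partial_iv)\Big)=0 .
\end{equation}

We need two facts when $\N$ is a surface. Let $a\ge b\ge0$ be the singular values of $dv$. Then $4|\Phi|=a^2-b^2$, and $\partial_iv\otimes\partial_iv$ has eigenvalues $a^2,b^2$. Hence, if $(\nabla\xi)^\circ$ is the trace free symmetric part of $\nabla\xi$,
\begin{equation}\label{alg}
\big|\nabla\xi(\partial_iv,\partial_iv)-(\dv\xi)(v)\,e(v)\big|\le C|(\nabla\xi)^\circ(v)||\Phi| .
\end{equation}
Next, given $q\in\N$, a covector $\eta$ at $q$ and a trace free bilinear form $L$ at $q$, there is a one-form $\xi$ with
\begin{equation}\label{jet}
\dv\xi=0,\qquad\xi(q)=\eta,\qquad\nabla\xi(q)=L,\qquad\|\xi\|_{C^2}\le C(|\eta|+|L|).
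\end{equation}
Indeed, take $\xi=*dH$, where $H$ is a quadratic polynomial in normal coordinates at $q$, multiplied by a cutoff.

\begin{lemma}\label{forms}
Let $\N$ be homogeneous or a surface. For each $q\in\N$ and $\eta\in T_q^*\N$ there is a one-form $\xi$ with $\xi(q)=\eta$ and $\|\xi\|_{C^1}\le C|\eta|$, such that for every smooth map $v$
$$|\nabla\xi(\partial_iv,\partial_iv)|\le C|\eta||v-q||\Phi| .$$
\end{lemma}
\begin{proof}
If $\N$ is homogeneous, the finite dimensional space of Killing fields spans every tangent space. Take $\xi$ dual to a Killing field, with a bound that is uniform by compactness. Then $\nabla\xi$ is skew and the left side vanishes. If $\N$ is a surface, use (\ref{jet}) with $L=0$ and (\ref{alg}).
\end{proof}

Every point of $\N$ has a neighborhood $U$ with a smooth map $w:\N\to\mathbb C^l$ such that
\begin{equation}\label{chart}
w\text{ is injective on }U,\qquad dw\circ Z=z\,dw\ \text{ on }U.
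\end{equation}
In the K\"ahler case, cut off a holomorphic chart. If $\beta=0$, take the embedding of $\N$. The next lemma is the key estimate of this section.

\begin{lemma}\label{drift}
Let $\N$ be homogeneous or a surface, let $w,U$ satisfy (\ref{chart}), and let $u$ be a regular solution on $[-1,0]$. Put
$$W(\sigma)=\int w(u(-\sigma))\psi_\sigma\,dx,\qquad q(\sigma)=q\big(u(-\sigma,\sqrt\sigma\,\cdot)\big).$$
Then $W$ is locally absolutely continuous on $(0,1]$. For a.e.\ $\sigma$, if $q(\sigma)\in U$, then
$$\sigma|W'(\sigma)|\le C_wP_\sigma(u(-\sigma)).$$
\end{lemma}
\begin{proof}
Absolute continuity follows from $\partial_tu\in L^2_{t,x}$. By scaling we compute at $\sigma=1$, with $v=u(-1)$ and $q=q(v)$. The equation for $\psi_\sigma$ gives
$$-W'=\int\psi\,dw(Z\tau(v))+z\int\partial_i\psi\,dw(\partial_iv).$$
Apply Lemma \ref{forms} to the real components of $dw(q)$. This yields a $\mathbb C^l$-valued one-form $\xi$ with $\xi(q)=dw(q)$. Subtracting $z$ times (\ref{cons}), we get
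$$-W'=\int\psi\,(dw\circ Z-z\xi)(\tau(v))+z\int\partial_i\psi\,(dw-\xi)(\partial_iv)-z\int\psi\,\nabla\xi(\partial_iv,\partial_iv).$$
The forms $dw\circ Z-z\xi$ and $dw-\xi$ vanish at $q$ and are bounded in $C^1$. Therefore
$$|W'|\le C_w\int g|v-q|\big(|\tau(v)|+|x||\nabla v|+|\Phi|\big),$$
which is at most $C_wP(v)$ by Lemma \ref{poin}.
\end{proof}

\begin{proposition}\label{noneck}
Homogeneous spaces and surfaces have no necks.
\end{proposition}
\begin{proof}
By scaling we may take $\ell_n=1$. It suffices to prove the assertion along a subsequence of any given subsequence. Put $v_n=u_n(0)$, $I_n=[r_n^2,r_n'^2]$ and $p_n(\sigma)=v_n(\sqrt\sigma,0)$. We may assume that $E(v_n;B_{\lambda_n})\to m$ and $p_n(r_n^2)\to p_0$. Choose $w,U$ as in (\ref{chart}) with $p_0\in U$, and define $W_n,q_n$ as in Lemma \ref{drift}.

Take any $\sigma_n\in I_n$. The sequence $u_n(\sigma_nt,\sqrt{\sigma_n}x)$ is almost stationary, and its energy measures at $t=0$ converge to $m\delta_0$. By Proposition \ref{summary}$(ii)$, along a subsequence, it converges at $t=0$ to a constant $p$, locally uniformly away from the origin. At $t=-1$ it converges to $p$ in $L^2_{loc}$, and its energy measures tend to $m\delta_0$. So the right side of (\ref{hardy}) tends to zero, and $q_n(\sigma_n)\to p$. Also $W_n(\sigma_n)\to w(p)$ and $F_{\sigma_n}(u_n(-\sigma_n))\to m$. Since $\sigma_n$ was arbitrary, we have uniformly in $\sigma\in I_n$
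\begin{equation}\label{unif}
|F_\sigma(u_n(-\sigma))-m|+|W_n(\sigma)-w(p_n(\sigma))|+\sup_{|x|=\sqrt\sigma}|v_n(x)-q_n(\sigma)|\to0 .
\end{equation}
Lemma \ref{mono} now gives $\int_{I_n}P_\sigma(u_n(-\sigma))\,d\sigma/\sigma\to0$.

Let $\eta>0$ be so small that $U$ contains the $2\eta$-ball of $\N$ about $p_0$. Suppose that, for infinitely many $n$, the curve $p_n$ reaches distance $\eta$ from $p_0$ on $I_n$, and let $\sigma_n^*$ be the first parameter at which it does. By (\ref{unif}), $q_n(\sigma)\in U$ on $[r_n^2,\sigma_n^*]$ for large $n$. Lemma \ref{drift} gives $W_n(\sigma_n^*)-W_n(r_n^2)\to0$. Hence $w(p_n(\sigma^*_n))\to w(p_0)$, which contradicts the injectivity of $w$. Thus $p_n\to p_0$ uniformly on $I_n$, and (\ref{unif}) completes the proof.
\end{proof}

Theorem \ref{thm2}$(a)$ follows from Propositions \ref{noneck} and \ref{summary}$(iv)$.

\subsection{H\"older continuity for surfaces}
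The following lemma is a variant of Allard's constancy lemma \cite{A}.

\begin{lemma}\label{const}
Let $\vartheta\in C_c^\infty(B_{1/2})$ be nonnegative with $\int\vartheta=1$. Let $\mathfrak n\in L^1(B_1)$ be integer valued, $\varepsilon>0$, and suppose that $|\int\mathfrak n\dv Y|\le\varepsilon\|\nabla Y\|_\infty$ for all $Y\in C_c^\infty(B_1;\R^2)$. Then $\dist(\int\vartheta\mathfrak n,\mathbb Z)\le C_\vartheta\varepsilon$.
\end{lemma}
\begin{proof}
By the Hahn-Banach theorem, $\partial_i\mathfrak n=\partial_j\nu_{ij}$ in $B_1$ for measures $\nu_{ij}$ of mass at most $C\varepsilon$. Extend these by zero, and mollify at a small scale $\delta$. Let $f=\partial_i\partial_j\Delta^{-1}\nu^\delta_{ij}$, where $\Delta^{-1}$ is the Newton potential. The weak type $(1,1)$ estimate for Calder\'on-Zygmund operators shows that $|f|\le C\varepsilon$ on at least half of $B_{1/2}$.

The function $\mathfrak n^\delta-f$ is harmonic in $B_{3/4}$. For $\phi\in C_c^\infty(B_{3/4})$ we have
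$$\Big|\int f\phi\Big|\le C\varepsilon\|\phi\|_{C^1},\qquad\Big|\int(\mathfrak n^\delta-f)\partial_i\phi\Big|\le C\varepsilon\|\phi\|_{C^2}.$$
By the mean value property, $|\nabla(\mathfrak n^\delta-f)|\le C\varepsilon$ on $B_{1/2}$. Therefore $|\mathfrak n^\delta-\int\vartheta\mathfrak n^\delta|\le|f|+C\varepsilon$ on $B_{1/2}$. Letting $\delta\to0$, we find a set of positive measure on which $|\mathfrak n-\int\vartheta\mathfrak n|\le C\varepsilon$.
\end{proof}

\begin{lemma}\label{loj}
Let $\N$ be a surface of area $|\N|$. Every smooth $v$ with $E(v)\le E_0$ satisfies
$$\dist\big(F(v),|\N|\mathbb Z\big)\le CP(v).$$
\end{lemma}
\begin{proof}
Assume $0<P:=P(v)<\infty$. Let $q=q(v)$, and let $\mu$ be the image of $g\,e(v)dx$ under $v$, so that $\mu(\N)=F(v)$. By (\ref{cons}) with $\phi=g$, (\ref{alg}) and Lemma \ref{poin},
\begin{equation}\label{stat}
\Big|\int\dv\xi\,d\mu\Big|\le C\Lambda P\qquad\text{if }\ |\xi(p)|+|(\nabla\xi)^\circ(p)|\le\Lambda|p-q|\ \text{ for all }p\in\N .
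\end{equation}
Fix once and for all two small coordinate discs in $\N$ with disjoint closures, in which the area element is a constant multiple of Lebesgue measure. One of them, $U$, has distance at least $1/C$ from $q$. Let $\vartheta$ be a fixed smooth probability density on $\N$ supported in the concentric disc of half the radius.

Let $\mathfrak n(y)$ be the number of preimages of $y$ in $B_1$. By the area formula, $\mathfrak n\,dA$ is the image of $ab\,1_{B_1}dx$, with $a,b$ the singular values of $dv$. We have $0\le e(v)-ab\le2|\Phi|$ and $|g-1_{B_1}|\le C|x|^2g$. Since $|v-q|\ge1/C$ on $v^{-1}(U)$, (\ref{hopf}) shows that $\mu-\mathfrak n\,dA$ has total variation at most $CP$ on $U$. By (\ref{stat}), for vector fields $Y$ supported in $U$,
$$\Big|\int\mathfrak n\dv Y\,dA\Big|\le CP\|Y\|_{C^1}.$$
Lemma \ref{const} now gives $\dist(\int\vartheta\,d\mu,\mathbb Z)\le CP$.

Finally, solve $\Delta_\N\varphi=1-|\N|\vartheta$. Adding to $d\varphi$ a form given by (\ref{jet}), we obtain $\xi$ bounded in $C^2$ with $\dv\xi=1-|\N|\vartheta$, $\xi(q)=0$ and $(\nabla\xi)^\circ(q)=0$. Then (\ref{stat}) gives $\big|\mu(\N)-|\N|\int\vartheta\,d\mu\big|\le CP$, and the lemma follows.
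\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}$(b)$]
Consider a point of $S$, say the origin, with mass $m$. Put $f(\sigma)=F_\sigma(u(T-\sigma))$. By Lemma \ref{mono} and (\ref{final}), $f(\sigma)$ decreases to $m$ as $\sigma\downarrow0$. Lemmas \ref{mono} and \ref{loj} give $\dist(f,|\N|\mathbb Z)\le C\sigma f'$ almost everywhere. Since $f'$ is integrable near $0$, it follows that $m\in|\N|\mathbb Z$. Hence $f-m\le C\sigma f'$ for small $\sigma$, and $f(\sigma)-m\le C\sigma^{\gamma_1}$ for some $\gamma_1\in(0,1)$.

Let $0<s\le\sigma$ and $\sigma'=\sqrt\sigma$, with $\sigma$ small. Use Lemma \ref{mono} with $t_0=T+\sigma$, and the bound $g_{\sigma+\sigma'}-g_{\sigma'}\le\sigma/\sigma'$. We get, with $\gamma_2=\gamma_1/2$,
\begin{equation}\label{decay}
F_{\sigma+s}(u(T-s))\le F_{\sigma+\sigma'}(u(T-\sigma'))\le f(\sigma')+E_0\sigma/\sigma'\le m+C\sigma^{\gamma_2}.
\end{equation}

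Letting $s\to0$ gives $E(u^*;B_r)\le Cr^{2\gamma_2}$. Since $|\nabla^2u^*|\le C|x|^{-2}$ near the origin, interpolation on annuli yields $|\nabla u^*|\le C|x|^{\gamma_2/2-1}$. So $u^*$ is H\"older continuous near the origin. Away from $S$ its gradient is bounded.

Taking $s=\sigma$ in (\ref{decay}) and subtracting $f(\sigma)\ge m$ gives $\int(g_{2\sigma}-g_\sigma)e(u(T-\sigma))\le C\sigma^{\gamma_2}$. Hence
$$\int_{B_{\sqrt\sigma}}|x|^2e(u(T-\sigma))\le C\sigma^{1+\gamma_2}.$$
Put $\sigma=T-t_n$ and consider a bubble with $a_{j,n}\to0$. By (\ref{conv}), the rescaled energy density is bounded below on a fixed disc. So the left side is at least a positive constant times $|a_{j,n}|^2+\lambda_{j,n}^2$. This proves $(b)$ with $\gamma=\gamma_2/2$.
\end{proof}

\section{Local estimates and the bubbling theorem}
In this section $\N$ is arbitrary. We prove Proposition \ref{summary} and Theorem \ref{thm1}.

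\begin{proof}[Proof of Proposition \ref{summary}$(i)$]
Use (\ref{loc}) with $\phi=\chi(x/R)^2$ for a cutoff $\chi$, apply Young's inequality, and let $R\to\infty$. This shows that $\tau(u)\in L^2([t_1,t_2]\times\R^2)$. So (\ref{loc}) extends to bounded Lipschitz weights. The choice $\phi=1$ gives the formula for $D$, and the two inequalities follow by Cauchy-Schwarz.
\end{proof}

\begin{lemma}\label{eps}
There is $\varepsilon_0>0$ such that, if $u$ is a smooth solution on $\mathcal C_r=[-r^2,0]\times\overline{B_r}$ with $\sup_tE(u(t);B_r)\le\varepsilon_0$, then $|\nabla^ku|\le C_kr^{-k}$ on $\mathcal C_{r/2}$ for all $k\ge1$.
\end{lemma}
\begin{proof}
This is the usual argument. Take $r=1$ and suppose first that $|\nabla u|\le2$ on $\mathcal C_1$. By (\ref{loc}), $\partial_tu$ is bounded in $L^2(\mathcal C_{3/4})$. Comparing $u$ with its means on discs of radius $|t-t'|^{1/4}$, we get $|u(t,x)-u(t',x)|\le C|t-t'|^{1/4}$ on $\mathcal C_{2/3}$. So cylinders of a fixed small size are mapped into single charts, which we take holomorphic if $\beta\ne0$. There the equation reads
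$$\partial_tw^a-z\Delta w^a=z\Gamma^a_{bc}(w)\partial_iw^b\partial_iw^c .$$
The right side is bounded and $\operatorname{Re}z>0$. Interior $L^p$ and Schauder estimates bound all derivatives on $\mathcal C_{1/2}$.

In general, choose $\theta\in[0,1)$ to maximize $(1-\theta)L$, where $L=\max_{\mathcal C_\theta}|\nabla u|$. Suppose $(1-\theta)L\ge2$. Rescale by $L$ around a point where the maximum is attained. We obtain a solution on $\mathcal C_1$ with $|\nabla u|\le2$ and $|\nabla u(0,0)|=1$. By the first step its energy in $B_1$ at time $0$ is bounded below, which is impossible for small $\varepsilon_0$. Thus $|\nabla u|\le8$ on $\mathcal C_{3/4}$, and the first step applies on smaller cylinders.
\end{proof}

We use the bubbling theorem for approximate harmonic maps \cite{Q,DT,QT,LW}. For the local form, see \cite[Theorem 1.1]{WWZ}.

\begin{proposition}\label{elliptic}
Let $v_n:\R^2\to\N$ be smooth, with $E(v_n)\le E_0$ and $\|\tau(v_n)\|_{L^2}\to0$. Along a subsequence, $v_n$ converges weakly in $W^{1,2}_{loc}$ to a harmonic map $\omega$, and
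$$e(v_n)dx\rightharpoonup e(\omega)dx+\sum_{x\in S_0}m_x\delta_x$$
with $S_0$ finite. Each $m_x$ is the sum of the energies of a nonempty finite family of bubbles, which are weak limits of maps $v_n(a_n+\lambda_n\cdot)$ with $a_n\to x$ and $\lambda_n\to0$. If $\omega$ is constant, its value lies on the image of one of these bubbles, regarded as a map on $\mathbb S^2$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{summary}$(ii)$]
By $(i)$ there are $s_n\in[-1,0]$ with $\|\tau(u_n(s_n))\|_{L^2}\to0$. Apply Proposition \ref{elliptic} to $u_n(s_n)$. By the two inequalities in $(i)$, the limits of the maps and of the energy measures are the same at all times, uniformly. Each point outside $S_0$ therefore has a neighborhood with energy below $\varepsilon_0$ at all times, for large $n$. Lemma \ref{eps} gives smooth convergence there.
\end{proof}

The next lemma replaces quantization. The finite dimensional reduction in its proof is the one used by Simon \cite{Si}.

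\begin{lemma}\label{sard}
The set $\Sigma$ has Lebesgue measure zero.
\end{lemma}
\begin{proof}
Regard bubbles as elements of the separable space $H^3(\mathbb S^2;\N)$, and fix one, $\omega$. Let $\Pi$ be the nearest point projection onto $\N$. The maps $\omega_V=\Pi(\omega+V)$, with $V\in H^3(\omega^*T\N)$ small, fill a neighborhood of $\omega$. Let $\mathcal T(V)$ be the orthogonal projection of $\tau(\omega_V)$ to $\omega^*T\N$. Then $\mathcal T$ is a $C^\infty$ map into $H^1(\omega^*T\N)$. Its derivative at $0$ is the Jacobi operator, which is elliptic and hence Fredholm. Let $\pi$ be a projection onto the range of this operator. By the implicit function theorem, $\{\pi\mathcal T=0\}$ is, near $0$, a finite dimensional smooth manifold $\mathcal Z$. Each harmonic map near $\omega$ corresponds to a point of $\mathcal Z$, and this point is critical for the smooth function $V\mapsto E(\omega_V)$ on $\mathcal Z$.

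Countably many such neighborhoods cover all bubbles. Call the corresponding functions $f_i:\mathcal Z_i\to\R$. Every nonzero element of $\Sigma$ is a critical value of one of the countably many smooth functions
$$f_{i_1}(V_1)+\dots+f_{i_k}(V_k)\quad\text{on }\ \mathcal Z_{i_1}\times\dots\times\mathcal Z_{i_k}.$$
Sard's theorem completes the proof.
\end{proof}

\begin{lemma}\label{neck}
Let $u_n$ be almost stationary and $v_n=u_n(0)$. Suppose that $\limsup E(v_n;B_b\setminus B_{\lambda_n})<E_*$, where $b>0$ is fixed. If $\lambda_n\ll r_n\le r_n'\ll1$, then
$$E(v_n;B_{r_n'}\setminus B_{r_n})\to0.$$
If $\N$ has no necks, the oscillation of $v_n$ on the closure of this annulus also tends to zero.
\end{lemma}
\begin{proof}
Suppose that along a subsequence $E(v_n;B_{r_n})\to m_1$ and $E(v_n;B_{r'_n})\to m_2>m_1$. Fix $m\in(m_1,m_2)$. For large $n$ choose $s_n\in[r_n,r_n']$ with $E(v_n;B_{s_n})=m$. Apply Proposition \ref{summary}$(ii)$ to $u_n(s_n^2t,s_nx)$. The limit measure has mass less than $E_*$ on $\R^2\setminus\{0\}$. So $\omega$ is constant and $S_0\subset\{0\}$. The limit measure is thus $m\delta_0$, and $m\in\Sigma$. We have shown that $(m_1,m_2)\subset\Sigma$, which contradicts Lemma \ref{sard}.

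For the last assertion, apply the first to radii $\tilde r_n,\tilde r_n'$ with $\lambda_n\ll\tilde r_n\ll r_n$ and $r_n'\ll\tilde r_n'\ll1$, and then use the definition.
\end{proof}

From now on put $\|f\|_\Omega=\|\nabla f\|_{L^2(\Omega)}$. If $\N$ has no necks, we add $\|f\|_{L^\infty(\Omega)}$ to this quantity. A \emph{cluster} of $v_n$ at $x$ is a sequence of finite sums
$$\B_n=\sum_j\Big(\omega_j\Big(\frac{\cdot-a_{j,n}}{\lambda_{j,n}}\Big)-\omega_j(\infty)\Big),\qquad a_{j,n}\to x,\quad\lambda_{j,n}\to0,$$
where the $\omega_j$ are bubbles, and (\ref{orth}) and (\ref{conv}) hold with $v_n$ in place of $u(t_n)$. Its energy is $\sum_jE(\omega_j)$. Note that $\|\B_n\|_{\R^2\setminus B_r(x)}\to0$ for every $r>0$.

\begin{proposition}\label{tree}
Let $u_n$ converge as in Proposition \ref{summary}$(ii)$, and put $v_n=u_n(0)$. Along a subsequence there are clusters $\B_n^x$ at the points $x\in S_0$, with energies $m_x$, such that for every $R$
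$$\Big\|v_n-\omega-\sum_{x\in S_0}\B^x_n\Big\|_{B_R}\to0 .$$
\end{proposition}
\begin{proof}
We use induction on an integer $k$ such that $m_x<kE_*$ for all $x$. If $k=1$, then $S_0$ is empty and the convergence is smooth. In general it suffices to treat a neighborhood of one point of $S_0$, say the origin, with mass $m$. The choice of scales below follows Parker \cite{P}.

Take $b>0$ such that $\overline{B_{3b}}\cap S_0=\{0\}$ and $E(\omega;B_{3b})<E_*/4$. Consider the discs with center in $\overline{B_b}$ and radius at most $b$ on which $v_n$ has energy at least $m-E_*/2$. Let $B_{\lambda_n}(y_n)$ be one of least radius. Then $0<\lambda_n\to0$. Also $y_n\to0$, since $m-E_*/2>E(\omega;B_{3b})$. Moreover
$$\limsup E\big(v_n;B_b(y_n)\setminus B_{\lambda_n}(y_n)\big)\le\tfrac34E_* .$$
So Lemma \ref{neck} applies to the annuli $A_n=B_{1/R_n}(y_n)\setminus B_{R_n\lambda_n}(y_n)$, whenever $R_n\to\infty$ and $R_n^2\lambda_n\le1$.

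By Proposition \ref{summary}$(ii)$, a subsequence of $\tilde v_n=v_n(y_n+\lambda_n\cdot)$ converges to a harmonic map $\tilde\omega$, with masses $\tilde m_y$. If $R_n$ grows slowly enough, then $E(\tilde v_n;B_{R_n})\to E(\tilde\omega)+\sum_y\tilde m_y$ and $E(v_n;B_{1/R_n}(y_n))\to m$. Since $E(v_n;A_n)\to0$,
$$E(\tilde\omega)+\sum_y\tilde m_y=m .$$
If $\tilde\omega$ were constant and there were a single mass, at $y$, the disc $B_{\lambda_n/2}(y_n+\lambda_ny)$ would contradict the minimality of $\lambda_n$. Hence $\tilde m_y\le m-E_*$ for every $y$. By induction we obtain clusters $\tilde\B_n^y$ for $\tilde v_n$. Put
$$\tilde\B_n=\tilde\omega-\tilde\omega(\infty)+\sum_y\tilde\B_n^y,\qquad\B_n=\tilde\B_n\Big(\frac{\cdot-y_n}{\lambda_n}\Big).$$
Then $\B_n$ is a cluster of $v_n$ at $0$ with energy $m$. Condition (\ref{orth}) holds because the bubbles in $\tilde\B_n^y$ concentrate at the distinct points $y$, while $\tilde\omega$ has unit scale.

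Slowing down $R_n$ if necessary, we have
$$\|\tilde v_n-\tilde\omega(\infty)-\tilde\B_n\|_{B_{R_n}}\to0,\qquad\|v_n-\omega\|_{B_b\setminus B_{1/R_n}(y_n)}\to0 .$$
Also $\|\tilde\B_n\|_{\R^2\setminus B_{R_n}}\to0$ and $\|\omega-\omega(0)\|_{B_{1/R_n}(y_n)}\to0$. Together with $E(v_n;A_n)\to0$, these limits show that $\nabla(v_n-\omega-\B_n)\to0$ in $L^2(B_b)$.

If $\N$ has no necks, then $\osc_{\overline{A_n}}v_n\to0$. On the two boundary circles of $A_n$, the map $v_n$ tends to $\tilde\omega(\infty)$ and to $\omega(0)$. So these points coincide, and $v_n-\omega-\B_n\to0$ uniformly on $B_b$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} and of Proposition \ref{summary}$(iii)$, $(iv)$]
Put $D(t)=E(u(t))-\lim_{s\to T}E(u(s))$, so that $D(t)\to0$. Let $\Omega_t=\{x:\dist(x,S)\ge\rho(t)\}$.

\smallskip
\emph{Step 1. The outer region when $T<\infty$.} By Proposition \ref{summary}$(i)$ there is a map $u^*$ with $\|u(t)-u^*\|_{L^2}=o(\rho(t))$. By (\ref{lip}), the measures $e(u(t))dx$ are tight as $t\to T$, and they converge to a measure $\mu_T$ satisfying (\ref{final}). Let $S$ be the finite set of atoms of $\mu_T$ of mass at least $\varepsilon_0$. Lemma \ref{eps} gives $u(t)\to u^*$ in $C^\infty_{loc}(\R^2\setminus S)$. Hence $\mu_T$ has the form stated in $(iii)$. We claim that
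\begin{equation}\label{outer}
\|\nabla(u(t)-u^*)\|_{L^2(\Omega_t)}+\|u(t)-u^*\|_{L^\infty(\Omega_t)}\to0 .
\end{equation}

For fixed small $r$, the gradients converge in $L^2(\{\dist(x,S)\ge r\})$, by local smooth convergence and tightness. On the rest of $\Omega_t$, both maps have energy at most $E(u^*;\{\dist(x,S)\le2r\})+o(1)$, by (\ref{final}). Letting $r\to0$ handles the first term.

For the second, write $\rho=\rho(t)$ and let $x\in\Omega_t$, $s\in[t-\rho^2,T)$. By (\ref{final}),
$$E(u(s);B_{\rho/4}(x))\le E(u^*;B_{\rho/2}(x))+o(1)\to0,$$
uniformly in $x$ and $s$. For $t$ near $T$, Lemma \ref{eps} gives $|\nabla^ku(s)|\le C_k\rho^{-k}$ on $B_{\rho/8}(x)$ for all $s\in[t,T)$. The same bounds hold for $u^*$, which completes the proof of $(iii)$. The gradient bounds and $\|u(t)-u^*\|_{L^2}=o(\rho)$ prove (\ref{outer}).

\smallskip
\emph{Step 2. The outer region when $T=\infty$.} For $\eta>0$ and $t>t_0$, (\ref{lip}) gives
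$$E\big(u(t);\{|x|\ge\eta\sqrt t\}\big)\le E\big(u(t_0);\{|x|\ge\eta\sqrt t/2\}\big)+D(t_0)+C\eta^{-1}\sqrt{D(t_0)} .$$
Letting $t\to\infty$ and then $t_0\to\infty$, we see that the left side tends to zero. So the first term of (\ref{outer}) tends to zero. If $u(0)-Q\in L^2$, then
$$\|u(t)-Q\|_{L^2}\le\|u(t_0)-Q\|_{L^2}+C\sqrt{tD(t_0)},$$
and so $\|u(t)-Q\|_{L^2}=o(\sqrt t)$. Lemma \ref{eps} gives $|\nabla u(t)|\le Ct^{-1/2}$ on $B_{\sqrt t/4}(x)$ for $x\in\Omega_t$ and $t$ large. Thus all of (\ref{outer}) holds with $u^*=Q$.

\smallskip
\emph{Step 3. The inner region.} Let $x_0\in S$ and $\ell_n=\rho(t_n)/2$. The sequence
\begin{equation}\label{resc}
u_n(s,y)=u(t_n+\ell_n^2s,x_0+\ell_ny),\qquad-1\le s\le0,
\end{equation}
is almost stationary. By (\ref{final}) or Step 2, its energy measures at $s=0$ converge to $m\delta_0$. Here $m=m_{x_0}$ if $T<\infty$, and $m=\lim E(u(t))$ if $T=\infty$. So its limit is a constant $p$. Proposition \ref{tree} gives a cluster of energy $m$, empty if $m=0$. In the original variables this is a sum $\B_n$ with
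$$\|u(t_n)-p-\B_n\|_{B_{\rho(t_n)}(x_0)}\to0,\qquad\|\B_n\|_{\R^2\setminus B_{\rho(t_n)}(x_0)}\to0 .$$
The energy of $u^*$ in $B_{\rho(t_n)}(x_0)$ tends to zero. Summing over $x_0\in S$ and using the first term of (\ref{outer}), we obtain $\|\nabla\mathcal R_n\|_{L^2}\to0$ and the energy identity. This proves Theorem \ref{thm1}.

\smallskip
\emph{Step 4. Uniform convergence.} Suppose that $\N$ has no necks. Let $T<\infty$, $0\in S$ and $0<r_n\le r_n'\to0$. Put $b_n=\sqrt{r_n'}$ and define $s_n$ by $\rho(s_n)=r_n^2$. By (\ref{outer}),
$$E\big(u(s_n);B_{b_n}\setminus B_{\rho(s_n)}\big)\to0.$$
The sequence $u(s_n+b_n^2s,b_ny)$ is almost stationary. Hence the oscillation of $u(s_n)$ on $\{r_n\le|x|\le r_n'\}$ tends to zero. By (\ref{outer}) the same is true of $u^*$. As $r_n,r_n'$ were arbitrary, $u^*$ has a limit at $0$.

Thus $u^*$ is continuous, whether $T$ is finite or not. Comparing Step 3 with (\ref{outer}) on the circle $|x-x_0|=\rho(t_n)$ gives $p=u^*(x_0)$. Therefore $\|\mathcal R_n\|_{L^\infty}\to0$.
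\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Apply Theorem \ref{thm1} at the first singular time $T$, or at $T=\infty$ if there is none. If $K=0$, no energy concentrates, so $T=\infty$ and $E(u(t))\to0$. It remains to exclude $K\ge1$.

In case $(i)$, $K\ge1$ gives $\lim E(u(t))\ge E_*\ge E(u_0)$. So the energy is constant, $u$ is stationary, and $u_0$ is a bubble. This was excluded.

In case $(ii)$, let $\mathsf d(v)$ be the integral of the pullback of the area form. Then $|\mathsf d(v)|\le E(v)$, with equality for bubbles, since they are weakly conformal. The area form is closed, so $\mathsf d(u(t))$ is constant, and it equals zero. Insert the decomposition of $\nabla u(t_n)$ into $\mathsf d(u(t_n))$. The mixed terms tend to zero, by (\ref{orth}) and the position of the scales, and the others converge by (\ref{conv}). Hence $\mathsf d(u^*)+\sum_j\mathsf d(\omega_j)=0$. If $K\ge1$, it follows that
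$$\lim E(u(t))\ge2|\mathsf d(\omega_1)|\ge2E_*\ge E(u_0).$$
Again $u_0$ is a bubble, which is impossible in degree zero.
\end{proof}

\section{The proof of Theorem \ref{thm3}}
We first reduce the problem to a Riemannian target.

\begin{lemma}\label{embed}
For any smooth metric $h$ on $M=\mathbb T^2\times\mathbb S^2$, there is a K\"ahler metric on $(\mathbb{CP}^1)^4$ that contains $(M,h)$ as a totally geodesic submanifold.
\end{lemma}
\begin{proof}
Let $h_0$ be the product of four round metrics. The map $\varsigma(z_1,z_2,z_3,z_4)=(\bar z_1,\bar z_2,\bar z_4,\bar z_3)$ is an antiholomorphic isometric involution. Its fixed set is diffeomorphic to $M$, and the normal bundle of this set is $J\,TM$. Parametrize a tubular neighborhood by $(p,v)\mapsto\exp_p(Jv)$, and put $\kappa(p,v)=(h-h_0)_p(v,v)$.

For a real function $\varphi$, let $\mathcal L\varphi=\frac12\big(\nabla^2\varphi(\cdot,\cdot)+\nabla^2\varphi(J\cdot,J\cdot)\big)$. The associated two-form is a constant multiple of $\sqrt{-1}\partial\bar\partial\varphi$, so $h_0+\mathcal L\varphi$ is K\"ahler if it is positive. Along $M$, for $a,b\in TM$,
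$$(h_0+\mathcal L\kappa)(a+Jb,a+Jb)=h(a,a)+h(b,b).$$
So $h_0+\mathcal L\kappa$ is positive near $M$. Let $\chi_\varepsilon=\chi(\log|v|/\log\varepsilon)$, where $0\le\chi\le1$ vanishes on $(-\infty,1]$ and equals $1$ on $[2,\infty)$. Since $\kappa$ vanishes to second order on $M$,
$$h_0+\mathcal L(\chi_\varepsilon\kappa)=(1-\chi_\varepsilon)h_0+\chi_\varepsilon(h_0+\mathcal L\kappa)+O(1/|\log\varepsilon|).$$
For small $\varepsilon$ this is a K\"ahler metric inducing $h$ on $M$. It is invariant under $\varsigma$, so the fixed set $M$ is totally geodesic.
\end{proof}

The target is a warped product of the kind used in \cite{T1}. On $\mathbb T^2=(\R/2\pi\mathbb Z)^2$, with coordinates $(r,\theta)$, take the metric
$$h_1=d\theta^2+\big(dr+2\sin^2(r/2)\,d\theta\big)^2 .$$
The field $\nabla\theta=\partial_\theta-2\sin^2(r/2)\partial_r$ has unit length, so its integral curves are geodesics. For $r\ne0$ put $y=\cot(r/2)$. One such geodesic is $\Gamma(s)=\{y=s,\ \theta=s\}$, $s\in\R$. It spirals to the circle $r=0$ as $s\to\infty$.

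Let $\chi\in C_c^\infty(-1,1)$ be nonnegative and equal to $1$ near $0$. Define
$$f=1+\sum_{k\in\mathbb Z}\chi(\theta+2\pi k-y)\,e^{-(\theta+2\pi k)^2}\quad(r\ne0),\qquad f=1\quad(r=0).$$
Each derivative of $f$ is bounded by a polynomial in $y$ times $e^{-(|y|-1)^2}$ for large $|y|$. So $f$ is smooth. Along the geodesic, $f=1+e^{-s^2}$ and $\nabla f=-2se^{-s^2}\Gamma'(s)$.

Give $M$ the metric $h=h_1+fh_{\mathbb S^2}$, and let $\N$ be given by Lemma \ref{embed}. Since $\nabla f$ is tangent to $\Gamma$, the map $(s,w)\mapsto(\Gamma(s),w)$ is a totally geodesic isometric immersion into $\N$ of
$$\widetilde M=\big(\R\times\mathbb S^2,\ ds^2+(1+e^{-s^2})h_{\mathbb S^2}\big).$$

Solve the heat flow into $\widetilde M$ with data $(1,w_0)$, where $w_0$ is smooth, of degree one, and constant outside a compact set. The manifold $\widetilde M$ has bounded geometry. By the standard theory there is a smooth finite energy solution $(s,w)$ on a maximal interval $[0,T)$. Its gradient is bounded on compact subintervals, and is unbounded if $T<\infty$. Then $u=(\Gamma(s),w)$ is a regular solution of (\ref{LL}), and
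\begin{equation}\label{scalar}
\partial_ts=\Delta s+se^{-s^2}|\nabla w|^2 .
\end{equation}
The maximum principle gives $s\ge1$. The degree of $w$ is conserved, so $E(u(t))\ge4\pi$. If $T<\infty$, then $S$ is not empty, since otherwise Step 1 above would bound the gradient.

Since $\int_0^T\|\tau(u)\|^2_{L^2}dt<\infty$, there are $t_n\to T$ with $\rho(t_n)\|\tau(u(t_n))\|_{L^2}\to0$. Fix $x_0\in S$ and consider the maps $u_n(0)$ from (\ref{resc}). A subsequence converges to a constant $p$, with a positive mass at the origin. By Proposition \ref{elliptic}, $p$ lies on the image of a bubble $\omega$. By Proposition \ref{summary}$(ii)$, rescalings $(\Gamma(s_n),w_n)$ of $u(t_n)$ converge to $\omega$ smoothly outside a finite set $S_0$.

Suppose that $s_n$ is bounded at some point outside $S_0$, along a subsequence. Since the gradients are locally bounded, a further subsequence of $(s_n,w_n)$ converges smoothly on $\R^2\setminus S_0$ to a harmonic map $(s_\infty,w_\infty)$ into $\widetilde M$. We have $s_\infty\ge1$, and by the stationary form of (\ref{scalar}),
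$$-\Delta s_\infty=s_\infty e^{-s_\infty^2}|\nabla w_\infty|^2\ge0 .$$
A positive superharmonic function on a finitely punctured plane is constant. So $s_\infty$ and then $w_\infty$ are constant, which is impossible because $\omega$ is a bubble. Hence $s_n\to\infty$ outside $S_0$, and the image of $\omega$ lies in $\{r=0\}$. In particular $r(p)=0$.

By (\ref{outer}), which holds for every target, $p=\lim_nu^*(x_0+\rho(t_n)e_1)$, where $e_1=(1,0)$. If $T=\infty$, then $p$ is the value of $u_0$ at infinity, where $r=\pi/2$. This is a contradiction, so $T<\infty$.

Outside $S$, $|\partial_ts|\le|\partial_tu|$ is locally bounded up to time $T$. So $u^*=(\Gamma(s^*),w^*)$ there, with $s^*\ge1$ continuous. Since $r(p)=0$, we have $s^*(x_0+\rho(t_n)e_1)\to\infty$. Thus $s^*$ takes all large values on every short segment from $x_0$ in the direction $e_1$, and the $\theta$ coordinate of $u^*$ takes every value there. So $u^*$ has no limit at $x_0$. Finally, $u^*+\mathcal R_n$ is continuous, so $\mathcal R_n$ cannot tend to zero in $L^\infty$. \qed

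\end{document}
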